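# Loss of Phase Coherence in Chains of Weakly Coupled Chaotic Oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the phase of a deterministic chain of chaotic oscillators, coupled with strength $\varepsilon\to0$, converges on lengths $\varepsilon^{-1}$ and times $\varepsilon^{-3}$ to the solution of the Kardar-Parisi-Zhang equation. The coupling may act back on the chaotic amplitudes and may break gauge invariance. The effective noise is white, and all coefficients are explicit. For generic attractive coupling the infinite chain loses its phase coherence on these scales, with Tracy-Widom fluctuations.

Locally coupled chaotic oscillators can rotate together over large distances. Whether this order survives in an infinite system depends on the roughness of the interface formed by their phases. Brunnet and Chaté [1] argued, in the spirit of [2], that this interface should obey the Kardar-Parisi-Zhang equation (KPZE) [3], and should therefore be rough in low dimensions. Their simulations of Rössler chains supported this only in part. They suspected that chaos, in the absence of gauge invariance, might not act as a white noise. Here we settle both points, in the weak-coupling limit, for chains of oscillators with uniformly expanding amplitude dynamics.

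## 1. Motivation

A Rössler oscillator has a strongly chaotic amplitude and an almost perfectly regular phase. We keep these two features and describe one oscillator, observed stroboscopically, by two angles $z=(a,\theta)$ and the map
$$F_0(a,\theta)=(S(a),\theta+\omega).$$
Here $S$ is any real-analytic circle map with $|S'|>1$. After an analytic change of the variable $a$, we may assume that it preserves the uniform measure. The frequency is Diophantine: $|e^{ik\omega}-1|\ge c|k|^{-C}$ for integers $k\neq0$. This holds for almost every $\omega$.

On a ring of $N\le\infty$ sites, the chain is
$$
\begin{aligned}
a_x(t+1)&=S(a_x)+\varepsilon A(z_{x-1},z_x,z_{x+1}),\\
\theta_x(t+1)&=\theta_x+\omega+\varepsilon\,[\Gamma(z_x,z_{x-1})+\Gamma(z_x,z_{x+1})]+\varepsilon^2B(z_{x-1},z_x,z_{x+1}).
\end{aligned}\tag{1}
$$
The functions $\Gamma,A,B$ are real-analytic and periodic, and $A,B$ are symmetric in their outer arguments. They are otherwise arbitrary. We allow $A,B$ to depend on $\varepsilon$, with uniform bounds on a fixed complex neighborhood of the torus. Gauge invariance, that is, invariance under a common shift of the phases, is not assumed.

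Initially $\theta_x=0$ and the $a_x$ are independent and uniform. There is no other randomness. Phases are followed as real numbers.

Let $\bar\Gamma(u)$ be the average of $\Gamma((a,\varphi),(a',\varphi+u))$ over $a,a',\varphi$, and put
$$\nu=\bar\Gamma'(0),\qquad \lambda=2\bar\Gamma''(0).\tag{2}$$
Next, set all phases equal to $\varphi$ in the square bracket of (1), subtract the average over the amplitudes, and call the result $g_x$. Let $\langle\cdot\rangle$ denote the average over independent uniform amplitudes and a uniform common phase. With time evolution given by $F_0$, define
$$D_k=\sum_{s\ge0}\langle g_0(0)g_k(s)\rangle+\sum_{s\ge1}\langle g_0(s)g_k(0)\rangle,\qquad D=\sum_kD_k\ge0.\tag{3}$$
The series converge exponentially, and $D_k=0$ for $|k|>2$.

The KPZE with these coefficients reads
$$\partial_T\mathfrak h=\nu\,\partial_X^2\mathfrak h+\frac\lambda2(\partial_X\mathfrak h)^2+\sqrt D\,\eta,\qquad \mathfrak h(0,\cdot)=0,\tag{4}$$
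where $\eta$ is standard space-time white noise. Put $\beta=\lambda/2\nu$ and $\Phi(h)=(e^{\beta h}-1)/\beta$, with $\Phi(h)=h$ if $\beta=0$. We use the Cole-Hopf solution: $\mathcal Y=\Phi(\mathfrak h)$ solves the Itô equation
$$\partial_T\mathcal Y=\nu\,\partial_X^2\mathcal Y+\sqrt D\,(1+\beta\mathcal Y)\eta .\tag{5}$$

**Theorem 1.** *Assume $\nu>0$. Let $\varepsilon\to0$ with $\varepsilon N\to\ell\in(0,\infty]$, the case $N=\infty$ included. There are constants $v=2\varepsilon\bar\Gamma(0)+O(\varepsilon^2|\log\varepsilon|^C)$ such that*
$$h_x(t)=\theta_x(t)-(\omega+v)t,\qquad x=X/\varepsilon,\quad t=T/\varepsilon^3,$$
*converges in law, locally uniformly in $(T,X)$, to the solution of (4) on the circle of length $\ell$, or on the line if $\ell=\infty$. All moments converge as well.*

Let $\mathcal M(t)$ be the spatial average of $e^{i\theta_x(t)}$, and $w^2(t)$ the mean square width of the interface.

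**Corollary 2.** *Let $\nu>0$ and $t=T/\varepsilon^3$. Take $\varepsilon\to0$ and then $T\to\infty$.*

*(a) For $N=\infty$, $|\mathcal M(t)|$ tends to $0$ if $D>0$, and to $1$ if $D=0$.*

*(b) For $N=\infty$ and $\lambda D\ne0$,*
$$\frac{h_0(t)+\lambda^3D^2T/(384\nu^4)}{(\lambda D^2T/4\nu^2)^{1/3}}\ \Longrightarrow\ \tfrac12\chi_{\rm GOE},$$
*where $\chi_{\rm GOE}$ has the GOE Tracy-Widom law.*

*(c) For $\ell<\infty$, $w^2(t)$ converges in law to the mean square width of a Brownian bridge. The limit has mean $D\ell/24\nu$.*

The condition $\lambda D\neq0$ holds for an open dense set of couplings (Sec. 4).

Since [1], KPZ scaling has been documented in many oscillator lattices by simulations and formal expansions [4]. Rigorous derivations of the KPZE start from stochastic dynamics: particle systems [5,6], noise-driven growth equations [7], or discrete growth rules [8]. The closest result is that of Adhikari and Chatterjee [8], who treat shift-equivariant rules driven by independent noise. They ask whether a noise that merely homogenizes would suffice.

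On the deterministic side, chaos is known to produce white noise in systems with finitely many variables [9,10]. For lattices, diffusion has been derived for energy-conserving coupled maps [11], and the heat equation for a harmonic chain under an external chaotic force [12]. We know of no earlier derivation of the KPZE from a deterministic chaotic lattice with two-way coupling.

The main difficulty is that the phases relax locally in a time $\varepsilon^{-1}$, but must be followed for a time $\varepsilon^{-3}$, uniformly in $N$. We first set up tools for this, and then apply them to (1).

## 2. Analytical procedure

Fix $T_0$ and consider times $t\le T_0\varepsilon^{-3}$. Information travels one site per step, so we may assume $c\varepsilon^{-1}\le N\le\varepsilon^{-4}$. Constants do not depend on $\varepsilon$, $N$, $x$ or $t$. Put
$$K=\lceil\log^2\varepsilon\rceil,\qquad n=\lfloor\varepsilon^{-1/4}\rfloor,\qquad b=\lfloor\varepsilon^{-5/4}\rfloor .$$
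The times $jn\le s<(j+1)n$ form *block* $j$.

We write $\tilde O(y)$ for a quantity bounded by $K^Cy$, and $O(\varepsilon^\infty)$ for one smaller than every power of $\varepsilon$. A random variable is *negligible* if all its $L^p$ norms $\|\cdot\|_p$ are $O(\varepsilon^\infty)$. Lattice norms are written $|\cdot|_p$. The map (1) is $F_\varepsilon$.

The first tool is a version of Dolgopyat's standard pairs [9], which were extended to long chains in [12]. Lift the amplitudes to $\mathbb R^N$. For matrices use the submultiplicative norm $\|M\|=\sum_ke^{|k|}\max_x|M_{x,x+k}|$.

**Lemma 3.** *There are $r\in(0,\frac12)$ and $\gamma<1$ such that the following holds for small $\varepsilon$ on $\Omega=\{a\in\mathbb C^N:|{\rm Im}\,a|_\infty<r\}$. There are holomorphic maps $H_t:\Omega\to\mathbb C^N$ and $V_t:\Omega\to\gamma\Omega$, real on $\mathbb R^N$, with*
$$\theta(t)=H_t(a(t)),\qquad a(t)=V_t(a(t+1)).$$
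*Their Jacobians satisfy $\|H_t'\|\le C\varepsilon$, $\|V_t'\|\le\gamma$ and $|\partial_x\log\det V_t'|\le C$. The off-diagonal part of $V_t'$ has norm at most $C\varepsilon$.*

*Proof.* On a small strip, the derivative of $S^{-1}$ has modulus between $c>0$ and some $\gamma_0<1$. Fix $\gamma\in(\gamma_0,1)$. The map $H_0$ is constant. Suppose that $\|H_t'\|\le C_1\varepsilon\le1$. Then $\hat A(a)=A(a,H_t(a))$ is bounded and holomorphic on $\Omega$, and $\|\hat A'\|\le C_2$ with $C_2$ independent of $C_1$. The same holds for $\hat B$, defined by $\theta(t+1)=H_t+\omega+\varepsilon\hat B$.

Let $V_t(\xi)$ be the fixed point of the contraction $a\mapsto S^{-1}(\xi-\varepsilon\hat A(a))$. Then
$$V_t'=(1+\varepsilon M\hat A')^{-1}M,$$
where $M$ is the diagonal matrix of derivatives of $S^{-1}$. This gives the bounds on $V_t'$. The map $H_{t+1}=(H_t+\omega+\varepsilon\hat B)\circ V_t$ satisfies $\|H_{t+1}'\|\le\gamma(C_1+C_2)\varepsilon$, which is at most $C_1\varepsilon$ if $C_1$ is large.

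Finally, Cauchy's estimate gives $|\partial_x\partial_{y'}\hat A_y|\le Ce^{-\max(|x-y|,|y'-y|)}$ on $\gamma\Omega$. Hence the entries of $\partial_xM$ and of $\partial_x(M\hat A')$ have bounded absolute sums. The bound on the determinant follows from $\partial\log\det G={\rm tr}(G^{-1}\partial G)$. ∎

To obtain a filtration, we observe the amplitudes imperfectly once per block. These observations do not affect the dynamics. Let the $\zeta_{j,x}$ be independent with density proportional to $1/\cosh$. Take an independent $o_0$ uniform on $[0,2\pi]^N$, and choose the lift $a(0)=o_0-\zeta_0$, which is uniform modulo $2\pi$. Put
$$o_j=a(jn)+\zeta_j,\qquad \mathcal G_j=\sigma(o_0,\dots,o_j),\qquad E_j=E[\,\cdot\,|\mathcal G_j].$$
Every $L^p$ norm of $|\zeta_j|_\infty$ is $O(K)$, and $e^{C\varepsilon|\zeta_j|_\infty}$ has bounded moments.

For $t\ge jn$, the conditional density $\rho$ of $a(t)$ given $\mathcal G_j$ extends holomorphically to $\Omega$, with $|\partial_x\log\rho|\le C$. Indeed, by Lemma 3 a time step turns a bound $L$ into $\gamma L+C$. By Bayes' formula an observation adds at most $\sup|\tanh|\le1$.

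Consider a real periodic function of the variables $(a,\theta)$ at a bounded number of sites. It may depend on $\varepsilon$.

- It is *tame* if it is holomorphic and $\tilde O(1)$ on a complex neighborhood of width $K^{-C}$. A tame function equals a trigonometric polynomial of degree $\tilde O(1)$, up to $O(\varepsilon^\infty)$.
- It is *oscillating* if it is a trigonometric polynomial of degree and size $\tilde O(1)$, all of whose monomials $e^{i(k\cdot a+l\cdot\theta)}$ have $|k|_\infty>K$.

**Lemma 4.** *Let $R$ be oscillating on a set of sites $\Lambda$, let $t\ge jn$, and let $\Psi$ be a bounded holomorphic function of $a(t)\in\Omega$. Let $\Psi^\#$ be the supremum of $|\Psi|$ over imaginary shifts of the coordinates in $\Lambda$ by at most $r/2$. Then*
$$|E_j[R(t)\Psi]|\le O(\varepsilon^\infty)\,E_j\Psi^\# .$$

*Proof.* In $\int e^{ik\cdot a+il\cdot H_t(a)}\Psi\rho\,da$, shift the contour by $\frac{ir}2\,{\rm sgn}\,k$. This gains a factor $e^{-rK/2}$. The modulus of $\rho$ changes by a bounded factor, and $|e^{il\cdot H_t}|\le e^{C\varepsilon|l|}\le2$. ∎

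Suppose that $R_x$ are the translates of an oscillating function of the sites within distance 3 of $x$. For a suitable $n_0=O(\log K)$ and all $jn\le s\le t$,
$$E_j[R_x(s)R_y(t)]=O(\varepsilon^\infty)\quad\text{if } |x-y|>6\ \text{ or }\ t-s\ge n_0.\tag{6}$$
To see this, take $\Psi=R_x(s)$. By Lemma 3, the shift gives its arguments imaginary parts $O(\varepsilon)$ in the first case and $O(\varepsilon+\gamma^{n_0})$ in the second. Hence $\Psi^\#=\tilde O(1)$.

The second tool solves the cohomological equation up to an oscillating remainder.

**Lemma 5.** *Let $f$ be tame, and let $\bar f(\theta)$ be its average over the amplitudes and over a common shift of the phases. Then*
$$f=\bar f+\chi\circ F_0-\chi+R+O(\varepsilon^\infty),$$
*with $\chi$ tame and $R$ oscillating, on the same sites as $f$. The construction is linear and commutes with permutations of the sites.*

*Proof.* Write $f=f^0(\theta)+f^1$, where $f^0$ is the amplitude average. Truncate the Fourier series of $f^0-\bar f$ at degree $\tilde O(1)$ and divide its coefficients by $e^{i\omega\sum_xl_x}-1$. The Diophantine condition shows that this gives a tame contribution to $\chi$.

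For $f^1$, let $\mathcal L$ be the transfer operator of the product of the maps $S$ on the sites concerned. It satisfies $\|\mathcal L^j\phi-\int\phi\|_\infty\le Ce^{-cj}\|\phi\|_{C^1}$ [13]. Let $\Pi$ project on the amplitude modes with $|k|_\infty\le K^2$, and set
$$\chi=-\sum_{j\ge0}\Pi(f^1\circ F_0^j).$$
By duality, each Fourier coefficient in $a$ is a geometrically convergent series of size $\tilde O(1)$, also for complex $\theta$. So $\chi$ is tame, and so is $R'=f^1-\chi\circ F_0+\chi$.

For $\phi=e^{-ik\cdot a}$ with $|k|_\infty\le K$, telescoping gives
$$\int R'\phi\,da=-\sum_{j\ge0}\int f^1(a,\theta+(j+1)\omega)\;\mathcal L^j(1-\Pi)\mathcal L\phi\;da .$$
The function $\mathcal L\phi$ is holomorphic and bounded by $e^{CK}$ on a fixed strip. Therefore $\|(1-\Pi)\mathcal L\phi\|_{C^1}\le e^{CK-cK^2}$, and these coefficients of $R'$ are $O(\varepsilon^\infty)$. Truncate $R'$ and delete them to obtain $R$. ∎

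We also need two standard facts. Let $\nabla$ and $\Delta$ be the lattice gradient and Laplacian, let $P=1+\varepsilon\nu\Delta$, and let $p_t$ be the kernel of $P^t$. For $i=0,1,2$,
$$|\nabla^ip_t|_1\le C(1+\varepsilon t)^{-i/2},\qquad |\nabla^ip_t|_2^2\le C(1+\varepsilon t)^{-i-1/2}.\tag{7}$$
Summing over $t\le T_0\varepsilon^{-3}$ gives
$$\sum_t\big(|p_t|_2^2+|\nabla p_t|_1\big)\le \frac C{\varepsilon^{2}},\qquad \sum_t|\nabla^2p_t|_1=\tilde O(\varepsilon^{-1}),\qquad \sum_t|p_t(\cdot+y)-p_t|_2^2\le \frac{C|y|}\varepsilon.\tag{8}$$
Second, martingale differences $d_j$ obey the Burkholder-Rosenthal inequality [14]: for $p\ge2$,
$$\Big\|\sum d_j\Big\|_p\le C_p\Big\|\sum E_jd_j^2\Big\|_{p/2}^{1/2}+C_p\Big(\sum\|d_j\|_p^p\Big)^{1/p}.\tag{9}$$

## 3. Chain of chaotic oscillators with general coupling

We now prove Theorem 1. The use of an approximate Cole-Hopf transformation follows [5,6]. The comparison with a directed polymer, with a quartic term that only shifts the velocity, is as in [8].

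### Stopping time

For the moment $v$ is any number with $|v-2\varepsilon\bar\Gamma(0)|\le\varepsilon$. Put
$$Y=\Phi(h),\qquad Z=e^{\beta h}=1+\beta Y,\qquad u_x=h_{x+1}-h_x .$$
The observed interface $\hat h(j)=H_{jn}(o_j)-(\omega+v)jn$ is $\mathcal G_j$-measurable, and defines $\hat Y,\hat Z$ in the same way. By Lemma 3,
$$|h(s)-\hat h(j)|_\infty\le C\varepsilon(n+|\zeta_j|_\infty),\qquad jn\le s\le(j+1)n.\tag{10}$$

Fix a small $\kappa>0$. Let $\tau$ be the first $j$ at which one of the following bounds fails:
$$
\begin{gathered}
|\hat Y|_\infty\le\varepsilon^{-\kappa},\qquad\min\hat Z\ge\varepsilon^\kappa,\qquad E_j|\zeta_j|_\infty\le n,\\
|\hat h_x-\hat h_y|\le\varepsilon^{-3\kappa}(\varepsilon|x-y|)^{1/2}\quad\text{for all }|x-y|\le\varepsilon^{-1/2}.
\end{gathered}\tag{11}
$$

We write $\xi\prec y$ if $\|\xi\|_p\le C_p\varepsilon^{-C\kappa}y$ for every $p$, with $C$ independent of $p$ and $\kappa$. Estimates on the chain in block $j$ are understood to carry the indicator of $\{j<\tau\}$. Estimates at time $Jn$ carry that of $\{J\le\tau\}$. Thus
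$$Z\prec1,\qquad u\prec\varepsilon^{1/2},\qquad Z(s)/\hat Z(j)-1\prec\varepsilon n.$$

### Equation for the Cole-Hopf variable

We have $Y_x(t+1)-Y_x(t)=\varepsilon Z_xf$, where $f$ is tame and
$$f=\Gamma(z_x,z_{x-1})+\Gamma(z_x,z_{x+1})-v/\varepsilon+O(\varepsilon).$$
Apply Lemma 5 to $f$. The coboundary satisfies
$$Z_x(\chi\circ F_0-\chi)=(Z_x\chi)(t+1)-(Z_x\chi)(t)+\varepsilon Z_xf',$$
where
$$f'=\varepsilon^{-1}\big(\chi\circ F_0-e^{\beta(h_x(t+1)-h_x(t))}\chi\circ F_\varepsilon\big).$$
By Cauchy's estimate, $f'$ is tame, and it involves one more site on each side. We repeat the operation on $f'$, and then once more. With $\tilde Y=Y-\varepsilon Z\chi$, the result is
$$\tilde Y_x(t+1)-\tilde Y_x(t)=\varepsilon Z_x\big[\bar\Gamma(u_x)+\bar\Gamma(-u_{x-1})-v/\varepsilon+\varepsilon\psi_x+R_x\big]+\tilde O(\varepsilon^4)Z_x.\tag{12}$$

Here $\chi_x,\psi_x,R_x$ collect the three steps and involve the sites within distance 3 of $x$. The first two are tame and $R_x$ is oscillating. The function $\psi_x$ depends only on phase differences and is symmetric under reflection about $x$. The first step alone gives
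$$\Gamma(z_x,z_{x-1})+\Gamma(z_x,z_{x+1})=\bar\Gamma(u_x)+\bar\Gamma(-u_{x-1})+\chi_x\circ F_0-\chi_x+R_x+\tilde O(\varepsilon).\tag{13}$$

We now expand (12) in $u$. We have $\Delta Y_x=Z_x[\Phi(u_x)+\Phi(-u_{x-1})]$, and the choice of $\beta$ gives
$$\bar\Gamma(u)-\bar\Gamma(0)-\nu\Phi(u)=c_3u^3+c_4u^4+O(u^5).$$
The cubic terms in (12) therefore form a difference $L_x-L_{x-1}$, with $L_x=c_3u_x^3$. By symmetry, the linear part of $\psi_x$ is a combination of the quantities $h_{x+k}+h_{x-k}-2h_x$. It is also such a difference, with $L$ linear in $u$. In both cases we use
$$Z_x(L_x-L_{x-1})=Z_xL_x-Z_{x-1}L_{x-1}+Z_x(e^{-\beta u_{x-1}}-1)L_{x-1}.$$
Up to gradients and higher orders, the remaining terms are $\varepsilon Z$ times a quartic form in $u$ and $\varepsilon^2Z$ times a quadratic form. Write their sum as $\varepsilon^3Z\,Q(\varepsilon^{-1/2}u)$. The polynomial $Q$ involves a bounded number of sites and has coefficients $\tilde O(1)$.

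For a sequence of fields $m(j)$, define
$$U(j)=\varepsilon^{1/2}\sum_{i=1}^b\nabla p_{in}*m(j-i).$$
Let $q$ be the mean of $Q(U)$ when the $m(j)$ are independent centered Gaussian fields with covariance $nD_{x-y}$. By (7), $q=\tilde O(1)$.

The cutoffs in Lemma 5 can be taken independent of $v$, so $q$ and $\psi(0)$ are continuous in $v$. By the intermediate value theorem we can fix $v$ so that
$$v=2\varepsilon\bar\Gamma(0)+\varepsilon^2\psi(0)+\varepsilon^3q .$$
Equation (12) then becomes
$$\tilde Y(t+1)=P\tilde Y+\varepsilon ZR+\varepsilon^3Z\,[Q(\varepsilon^{-1/2}u)-q]+e_0+\nabla e_1+\Delta e_2,\tag{14}$$
with
$$e_0\prec\varepsilon^{7/2},\qquad e_1\prec\varepsilon^{5/2},\qquad e_2=\nu\varepsilon^2Z\chi\prec\varepsilon^2.$$
From (13), $\tilde h=h-\varepsilon\chi$ obeys the cruder equation
$$\tilde h(t+1)=P\tilde h+\varepsilon R+e_3,\qquad e_3\prec\varepsilon^2.\tag{15}$$

### The effective noise

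**Lemma 6.** *After adding independent random signs to the filtration, there are $\mathcal G_{j+1}$-measurable fields $m(j)$ with the following properties.*

*(i) With nonrandom bounds, $E_jm_x(j)=0$, $m_x(j)=\tilde O(n)$, and*
$$E_j[m_x(j)m_y(j)]=\begin{cases}n\,(D_{x-y}+\tilde O(\varepsilon^{1/8})),&|x-y|\le6,\\ O(\varepsilon^\infty),&|x-y|>6.\end{cases}$$

*(ii) Let $k_t=P^tk_0$ with $|k_0|_1\le2$. For $I<J$,*
$$\varepsilon\sum_{s=In}^{Jn-1}k_{Jn-1-s}*(ZR)(s)-\varepsilon\sum_{j=I}^{J-1}k_{(J-j)n}*(\hat Zm)(j)\prec\varepsilon+\varepsilon^{9/8}\Big(\sum_{t\le(J-I)n}|k_t|_2^2\Big)^{1/2}.$$
*The same holds with $Z$ and $\hat Z$ replaced by $1$.*

*Proof.* (i) Following Bernstein's blocking method, we leave out the last $K$ steps of each block. For $j<\tau$ put
$$\Sigma_x=\sum_{jn\le s<(j+1)n-K}R_x(s),\qquad m_x(j)=E_{j+1}\Sigma_x-E_j\Sigma_x .$$
Lemma 4 gives $E_j\Sigma_x=O(\varepsilon^\infty)$. As a function of $a((j+1)n)$, the sum $\Sigma_x$ has Lipschitz constant $\tilde O(\gamma^K)$. It thus differs from its value at $o_{j+1}$ by $O(\varepsilon^\infty)|\zeta_{j+1}|_\infty$. Since $\zeta_{j+1}$ is independent of $\mathcal G_j$, we get $E_j(m_x-\Sigma_x)^2=O(\varepsilon^\infty)$.

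By (6), only distances $|x-y|\le6$ and time lags $i<n_0$ contribute to $E_j[\Sigma_x\Sigma_y]$. For these lags $C^i=\tilde O(1)$. Hence $f_i=R_x\cdot R_y\circ F_0^i$ is tame, and $R_x(s)R_y(s+i)=f_i(s)+\tilde O(\varepsilon)$.

Apply Lemma 5 to $f_i$ and sum over the block. The coboundary telescopes up to $\tilde O(1+\varepsilon n)$. The oscillating part has conditional mean $O(\varepsilon^\infty)$. Moreover $\bar f_i=\langle f_i\rangle+\tilde O(|u|_\infty)$, and $nE_j|u|_\infty\le1$ by (10) and (11). Thus
$$\sum_sE_jf_i(s)=n\langle f_i\rangle+\tilde O(1).$$

The same computation applies to the uncoupled chain with a uniform common phase. So $E_j[\Sigma_x\Sigma_y]$ equals its value in that chain, up to $\tilde O(1)$. In that chain, (13) and the Diophantine condition give $\Sigma_x=\sum_sg_x(s)+\tilde O(1)$. By (3), the covariance is $nD_{x-y}+\tilde O(\sqrt n)$, as claimed.

For $j\ge\tau$ we continue the sequence artificially. The sequence $D_k$ is positive semidefinite with finite support, so the Fejér-Riesz theorem gives $D_k=\sum_i\alpha_i\alpha_{i+k}$ with finitely many real $\alpha_i$. Take $m_x(j)=\sqrt n\sum_i\alpha_i\sigma_{j,x+i}$, with fresh independent signs $\sigma_{j,x}$.

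(ii) Up to a negligible term, the difference at site $x$ is $\varepsilon\sum_j\Xi_j$, where
$$\Xi_j=1_{j<\tau}\sum_{s\in\text{block }j}\sum_yc_y(s)R_y(s),$$
$$c_y(s)=k_{Jn-1-s}(x-y)Z_y(s)-k_{(J-j)n}(x-y)\hat Z_y(j)1_{s<(j+1)n-K}.$$
Within a block, the kernel changes by a relative amount $O(\varepsilon n)$ in $\ell^1$ and in $\ell^2$. Together with (10), this gives, for $i=1,2$,
$$\sum_s|c(s)|_i\prec(\varepsilon n^2+K)\,|k_{(J-j)n}|_i\prec|k_{(J-j)n}|_i .$$
This bound persists under the imaginary shifts of Lemma 4.

The case $i=1$ gives $\Xi_j\prec1$. By Lemma 4, $E_j\Xi_j$ is negligible. So are the terms with $|y-y'|>6$ in $E_j(\sum_yc_y(s)R_y(s))^2$. The case $i=2$ and Minkowski's inequality in $s$ then give $E_j\Xi_j^2\prec|k_{(J-j)n}|_2^2$, up to a negligible term.

As in (i), $\Xi_j-E_{j+2}\Xi_j$ is negligible. We may therefore apply (9), with $p$ large, to even and odd $j$ separately. Since $\sum_j|k_{(J-j)n}|_2^2\le n^{-1}\sum_t|k_t|_2^2$, the claim follows. ∎

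We record the form of (9) that we will use. Let $|k_j|_1\le2$, and let $c(j)$ be $\mathcal G_j$-measurable fields, with $\|c(j)\|_p=\max_x\|c_x(j)\|_p$. For $p\ge24$,
$$\Big\|\varepsilon\sum_jk_j*(cm)(j)\Big\|_p^2\le C_p\,\varepsilon^2n\sum_j|k_j|_2^2\|c(j)\|_p^2+C_p\,\varepsilon\max_j\|c(j)\|_p^2.\tag{16}$$
The first term comes from the covariance in Lemma 6(i). The second uses $\tilde O(\varepsilon n)\,\varepsilon^{-3/p}\le\varepsilon^{1/2}$.

### Averaging of the nonlinear terms

**Lemma 7.**
$$\varepsilon^3\sum_{s<Jn}p_{Jn-1-s}*\big(Z\,[Q(\varepsilon^{-1/2}u)-q]\big)(s)\prec\varepsilon^{1/8}.$$

*Proof.* For $j\ge b$, solve (15) by Duhamel's formula between the times $(j-b)n$ and $jn$. This window has length $bn\asymp\varepsilon^{-3/2}$. The kernel $p_{bn}$ has mass $O(\varepsilon^\infty)$ beyond the distance $K\varepsilon^{-1/4}$. Within that distance, the increments of $h$ are $\prec\varepsilon^{3/8}$ by (10) and (11). Using (7), (16) and Lemma 6(ii), we find the following contributions, in the sense of $\prec$.

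| Term | to $h(jn)-h((j-b)n)$ | to $u(jn)-\varepsilon^{1/2}U(j)$ |
|---|---|---|
| initial profile | $\varepsilon^{3/8}$ | $\varepsilon^{1/4}\varepsilon^{3/8}$ |
| $e_3$ and $\varepsilon\chi$ | $\varepsilon^{1/2}$ | $\varepsilon^{3/4}$ |
| noise | $\varepsilon^{3/8}$ | $\varepsilon^{5/8}$ |

Also $U\prec1$ by (16), and the first $b$ blocks contribute $\prec\varepsilon^{3/2}$ to the sum in the lemma. Up to an error $\prec\varepsilon^{1/8}$, that sum therefore equals
$$\varepsilon^3n\sum_{b\le j<J}p_{(J-j)n}*\big(1_{j-b<\tau}\,\hat Z(j-b)\,[Q(U(j))-q]\big).\tag{17}$$

We claim that $E_{j-b}Q(U(j))=q+\tilde O(\varepsilon^{1/8})$. By polarization, it suffices to compute the second and fourth moments of a fixed linear combination $L$ of neighboring values of $U(j)$.

Such an $L$ is a sum of $b$ martingale differences $d_i=\tilde O(\varepsilon^{1/4})$. By Lemma 6(i), their conditional variances are $\sigma_i^2+\tilde O(\varepsilon^{1/8})s_i$. Here $\sigma_i^2$ is the variance in the Gaussian case, and $s_i$ is $\varepsilon n$ times the squared $\ell^2$ norm of the corresponding kernel $\nabla p$. By (7), we have $\sigma_i^2\le Cs_i\le C\varepsilon n$ and $\sum s_i\le C$.

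Conditionally on $\mathcal G_{j-b}$, the partial sums $L_i$ thus satisfy
$$EL_{i+1}^2-EL_i^2=\sigma_i^2+\tilde O(\varepsilon^{1/8})s_i,\qquad EL_{i+1}^4-EL_i^4=6\sigma_i^2EL_i^2+\tilde O(\varepsilon^{1/8})s_i .$$
Summing gives $EL^2=\sum\sigma_i^2$ and $EL^4=3(\sum\sigma_i^2)^2$, up to $\tilde O(\varepsilon^{1/8})$. This proves the claim.

The conditional means therefore contribute $\prec\varepsilon^{1/8}$ to (17). What remains splits into $b$ martingales, according to $j$ modulo $b$. By (9) it is $\prec\varepsilon^3nb\,(J/b)^{1/2}\le C\varepsilon^{3/4}$. ∎

### The linear equation

Define
$$W(J)=\varepsilon\sum_{j<J}p_{(J-j)n}*\big((1+\beta W)m\big)(j),\qquad\mathcal Z=1+\beta W.\tag{18}$$
Then $\mathcal Z(j+1)=P^n[(1+\beta\varepsilon m(j))\mathcal Z(j)]$. This is positive because $\varepsilon m=\tilde O(\varepsilon^{3/4})$.

**Lemma 8.** *All moments of $W$ and of $1/\mathcal Z$ are bounded. The rescaled field $\Phi^{-1}(W)$ converges in law to $\mathfrak h$, locally uniformly.*

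*Proof.* Let $\epsilon_1=\varepsilon^3n$ be the macroscopic length of a block. By (7) and (16), $y(J)=\|W(J)\|_p^2$ satisfies
$$y(J)\le y_0+C\sum_{j<J}\Big(\frac{\epsilon_1}{J-j}\Big)^{1/2}y(j)+C\varepsilon\max_{j<J}y(j),\tag{19}$$
with $y_0=C$. Multiply by $e^{-MJ\epsilon_1}$, with $M$ large, and take the maximum over $J$. This shows that (19) implies $y\le Cy_0$.

For the negative moments we use a Lindeberg replacement. Let $\mathcal Z'$ obey the same recursion as $\mathcal Z$, with the factors $1+\beta\varepsilon m_x(j)$ replaced by $e^{\sigma G_{j,x}-\sigma^2/2}$. Here the $G_{j,x}$ are independent standard Gaussians and $\sigma^2=M\varepsilon^2n$.

Replace the factors one block at a time, starting from the last. Condition on $\mathcal G_j$ and on the later, already replaced, blocks. The final value is then a constant times $1+\xi$. Here $\xi$ is the average of the centered factors of block $j$ against a fixed probability vector $\mu$.

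For the original factors, Lemma 6(i) gives $E(1+\xi)^{-p}\le1+C_p\varepsilon^2n|\mu|_2^2$. For the new ones, bound $(1+\xi)^{-p}$ below by its cubic Taylor polynomial. Since $E\xi^3=O(\sigma^4)|\mu|_2^2$, this gives $E(1+\xi)^{-p}\ge1+c_p\sigma^2|\mu|_2^2$. For $M$ large, it follows that $E\mathcal Z^{-p}\le E\mathcal Z'^{-p}$.

The last moment is bounded by Talagrand's argument, in the form used in [15]. Let $I$ count the block times at which two independent walks meet. Then $E\mathcal Z'=1$ and
$$E\mathcal Z'^2=Ee^{\sigma^2I},\qquad E|\nabla_G\mathcal Z'|^2=E[\sigma^2Ie^{\sigma^2I}]\le Ee^{2\sigma^2I}.$$
Both right sides are second moments of such recursions, and are bounded by (19). By the Paley-Zygmund and Markov inequalities, the set $\mathcal A=\{\mathcal Z'\ge\frac12,\ |\nabla_G\mathcal Z'|\le C\}$ has probability at least $c>0$. Since $\log\mathcal Z'$ is convex in $G$,
$$\log\mathcal Z'\ge-\log2-2C\,{\rm dist}(G,\mathcal A).$$
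Gaussian concentration now bounds all negative moments.

Next, (16) and the heat kernel estimates give
$$\|W_x(J)-W_{x'}(J')\|_p\le C_p\big[(\varepsilon|x-x'|)^{1/2}+(\epsilon_1|J-J'|)^{1/6}\big].$$
By the negative moments, $\Phi^{-1}(W)$ obeys the same bounds. Both fields are tight by Kolmogorov's criterion.

Finally, let $\phi$ be a smooth test function of compact support, and put $(W,\phi)=\varepsilon\sum_xW_x\phi(\varepsilon x)$. In one block, $(W,\phi)$ has drift
$$(W,(P^n-1)\phi)=\epsilon_1[\nu(W,\phi'')+o(1)].$$
By Lemma 6(i) and the increment bound, its conditional variance is $\epsilon_1[D(\mathcal Z^2,\phi^2)+o(1)]$. The errors tend to zero in every $L^p$. So every limit point solves the martingale problem for (5) and has bounded moments. That problem has a unique solution [5,16]. ∎

### Proof of Theorem 1

Solve (14) by Duhamel's formula. By (8), the terms $e_0,e_1,e_2$ contribute $\prec\varepsilon^{1/2}$. Lemmas 6 and 7 then give
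$$\hat Y(J)-\varepsilon\sum_{j<J}p_{(J-j)n}*(\hat Zm)(j)\prec\varepsilon^{1/8}.$$
Subtract (18) and use (16). The quantity $y(J)=\|1_{J\le\tau}(\hat Y-W)(J)\|_p^2$ satisfies (19) with $y_0=C_p\varepsilon^{1/4-C\kappa}$. Hence
$$\hat Y(J)-W(J)\prec\varepsilon^{1/8}.\tag{20}$$

It remains to show that $\{\tau=J\}$ has probability $O(\varepsilon^\infty)$. We take $\kappa$ small and use Markov's inequality with high moments, which allows union bounds over sites and times. The first two bounds in (11) follow from (20) and Lemma 8. The third follows from the moments of $|\zeta_J|_\infty$.

For the fourth, take $1\le y\le\varepsilon^{-1/2}$ and solve (14) with the kernel $k_t=p_t(\cdot+y)-p_t$. By (8), all terms other than the noise contribute $\prec\varepsilon y\le\varepsilon^{1/4}(\varepsilon y)^{1/2}$. With (10) and Lemma 6(ii), we get
$$\hat Y_{x+y}(J)-\hat Y_x(J)-\varepsilon\sum_{j<J}1_{j<\tau}\big(k_{(J-j)n}*(\hat Zm)(j)\big)_x\prec\varepsilon^{1/8}(\varepsilon y)^{1/2}.$$
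By (8), (11) and (16), the sum has $L^p$ norm at most $C_p\varepsilon^{-\kappa}(\varepsilon y)^{1/2}$. Outside an event of probability $O(\varepsilon^\infty)$, the increments of $\hat Y(J)$ are thus at most $\varepsilon^{-3\kappa/2}(\varepsilon y)^{1/2}$. Dividing by $\min\hat Z\ge\varepsilon^\kappa$ gives the fourth bound.

So $\tau$ exceeds the time horizon, except with probability $O(\varepsilon^\infty)$. In all cases $|h|\le C\varepsilon^{-2}$. By (10), (20) and Lemma 8, the difference $h-\Phi^{-1}(W)$ tends to zero, uniformly in sites and times, in every $L^p$. Lemma 8 completes the proof. ∎

### Proof of Corollary 2

We use two known results on the KPZE with $\nu=\frac12$, $\lambda=D=1$ and flat initial data.

- On the line, $T^{-1/3}(\mathfrak h(T,0)+T/24)\Rightarrow\frac12\chi_{\rm GOE}$ [17].
- On a circle, $\mathfrak h(T,\cdot)-\mathfrak h(T,0)$ converges in law, uniformly, to a Brownian bridge [18].

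Equation (4) reduces to this case in the units
$$X_c=\frac{8\nu^3}{\lambda^2D},\qquad T_c=\frac{32\nu^5}{\lambda^4D^2},\qquad\mathfrak h_c=\frac{2\nu}\lambda.\tag{21}$$
Together with Theorem 1, this gives (b) and (c), with a bridge of diffusion coefficient $D/2\nu$. For $\lambda D=0$, statement (c) is a direct Gaussian computation.

For (a), the field $\theta_x(t)$ is stationary and finitely dependent in $x$. Hence $\mathcal M(t)=Ee^{i\theta_0(t)}$ almost surely, and $|\mathcal M(t)|\to|Ee^{i\mathfrak h(T,0)}|$ as $\varepsilon\to0$. If $\lambda D=0$, then $\mathfrak h(T,0)$ is Gaussian with variance $D\sqrt{T/2\pi\nu}$, and (a) follows.

If $\lambda D\neq0$, a diverging width does not by itself control the phase modulo $2\pi$. We use an argument akin to the variance bounds of [19]. The variable $e^{\beta\mathfrak h(T,0)}$ is the partition function of a continuum directed polymer $(X_s)_{s\le T}$ with a free end [20]. Call its Gibbs measure $\mu$.

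Inserting the weight $e^{\alpha X_s}$ multiplies the partition function, in law, by $e^{\nu\alpha^2s}$. This follows from the Cameron-Martin formula and the shear invariance of white noise. By the Tracy-Widom limit, uniformly in $s\le T$,
$$\log\mu(e^{\alpha X_s})=\nu\alpha^2s+O(T^{1/3})\quad\text{in probability}.$$
Take $\alpha=\pm T^{-1/3}$ and $L=T^{3/4}$. Then Markov's inequality gives $\sup_sE\mu(|X_s|>L)\to0$.

Let $G$ be the integral of $\eta$ over $[0,T]\times[-L,L]$. Gaussian integration by parts gives
$$E\big[Ge^{i\mathfrak h(T,0)}\big]=i\sqrt D\,E\Big[e^{i\mathfrak h(T,0)}\int_0^T\mu(|X_s|\le L)\,ds\Big].$$
The left side has modulus at most $\sqrt{2LT}$. Therefore $|Ee^{i\mathfrak h(T,0)}|\le\sqrt{2L/DT}+o(1)\to0$. ∎

## 4. Chain of chaotic oscillators with diffusive-dispersive coupling

In [1], KPZ growth appeared quickly when the coupling had a dispersive part, and was not seen with purely diffusive coupling. Formulas (2) and (3) exhibit a mechanism for such a contrast.

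Give each oscillator a positive, analytic, nonconstant radius $\varrho(a)$, and put $\mathcal A_x=\varrho(a_x)e^{i\theta_x}$. Let the coupling shift $\theta_x$ by the change of argument under
$$\mathcal A\mapsto\mathcal A+\varepsilon(1+i\delta)\Delta\mathcal A,$$
where $\delta$ measures dispersion. The amplitude coupling $A$ remains arbitrary. This is a chain of the form (1), with
$$\Gamma=\frac{\varrho(a')}{\varrho(a)}\,\big[\sin(\theta'-\theta)+\delta\cos(\theta'-\theta)\big]-\delta .$$

**Proposition 9.** *For this chain, $\nu=\langle\varrho\rangle\langle1/\varrho\rangle>1$, $\lambda=-2\delta\nu$ and $D=\delta^2D_*$, where $D_*>0$ depends only on $S$ and $\varrho$.*

*Proof.* We have $\bar\Gamma(u)=\nu(\sin u+\delta\cos u)-\delta$, and $g_x$ is proportional to $\delta$. It remains to show that $D_*>0$.

Let $\varrho_1$ and $\varrho_2$ be the centered versions of $\varrho$ and $1/\varrho$. At $\delta=1$, the sum $\sum_xg_x$ consists of one-site terms and of the bond terms $f(a_x,a_{x+1})$, where
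$$f(a,a')=\varrho_1(a)\varrho_2(a')+\varrho_2(a)\varrho_1(a').$$
Distinct terms are uncorrelated at all time lags. So $D_*$ is at least the asymptotic variance of $f$ under $S\times S$.

If this variance vanished, $f$ would be a continuous coboundary, by the Livšic criterion for expanding maps [21]. Integrating over the invariant diagonal $a=a'$ would then give $\langle\varrho_1\varrho_2\rangle=0$. But $\langle\varrho_1\varrho_2\rangle=1-\nu<0$. ∎

For $\delta=0$, a flat interface stays exactly flat forever, although the amplitudes are chaotic. Any $\delta\neq0$ destroys coherence in the sense of Corollary 2. By (21), the crossover scales in lattice units are
$$\frac{X_c}{\varepsilon}=\frac{2\nu}{D_*\,\varepsilon\,\delta^4},\qquad\frac{T_c}{\varepsilon^3}=\frac{2\nu}{D_*^2\,\varepsilon^3\,\delta^8}.$$
Halving the dispersion thus delays KPZ growth by a factor 256.

The example also proves genericity. In the $C^1$ topology, $\lambda$ is a continuous linear form in $\Gamma$ and $D$ is a continuous quadratic form. Neither vanishes identically, so $\lambda D\ne0$ on an open dense set.

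## 5. Discussion

For the chains (1), the Langevin description proposed in [1] is exact at weak coupling. The saturated width $D\ell/24\nu$ and the growth scale $(\lambda D^2T/4\nu^2)^{1/3}$, against which the simulations were tested, follow from the deterministic dynamics with no fitted coefficient. Coherence is lost on the time scale $\varepsilon^{-3}$ precisely when the sum (3) is positive.

Broken gauge invariance does not color the effective noise. It affects the value of $D$, while $\nu$ and $\lambda$ depend only on the phase-averaged coupling. The feedback $A$ of the phases on the chaos does not appear in (4) at all. It can only shift the collective frequency $\omega+v$.

These results have three limitations. First, the oscillators are uniformly expanding idealizations, and the Rössler flow itself is not covered. Section 4 therefore suggests an explanation of the discrepancies in [1] without proving it for that system. Second, the limit $\varepsilon\to0$ is taken before $T\to\infty$. When $D>0$, the order parameter of the infinite chain falls below any given threshold for every small enough fixed $\varepsilon$, but we do not control it at arbitrarily late times, when phase slips may occur. Third, two-dimensional lattices are not treated. Their crossover scales are expected to be exponentially large in $1/\varepsilon$, beyond the reach of the present expansion.
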